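# Subexponential algorithms for boundedness, completeness of vertex–facet incidences, and convex hulls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joswig, Kaibel, Pfetsch and Ziegler proved that the vertex–facet incidences of a pointed polyhedron determine whether it is bounded. Their algorithm takes exponential time. For a polyhedron with $m$ facets and $n$ vertices, we decide boundedness in time $m^{O(\sqrt n)}$. If the dimension $d$ is also given, we decide it in time $m^{O(\sqrt{d\log n})}n^{O(1)}$. The latter bound extends to the completeness problem of Joswig and Ziegler. Up to a factor polynomial in the input length, it also holds for polytope verification and for facet and vertex enumeration of arbitrary polytopes. All the algorithms are deterministic, and no non-degeneracy is assumed.

## 1. Introduction

We consider four problems, always in dimension $d\ge1$.

- **Boundedness.** Given the vertex–facet incidence matrix of a pointed polyhedron, decide whether the polyhedron is bounded.
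- **Completeness.** Given $d$ and a submatrix of the incidence matrix of a $d$-polytope, decide whether it is the whole matrix.
- **Verification.** Given rational points and rational linear inequalities, decide whether the convex hull of the points equals the solution set of the inequalities.
- **Enumeration.** List the facets of a polytope given by points, or the vertices of a polytope given by inequalities.

### Previous results

Joswig, Kaibel, Pfetsch and Ziegler [13, Section 4] solve Boundedness by computing the Möbius function of the poset of vertex sets of faces. Their algorithm builds this poset, which has at least $2^{d+1}-2$ elements for every $d$-polytope.

Joswig and Ziegler [14] solve Completeness by a homology computation. It takes polynomial time for simple or simplicial polytopes and exponential time in general. They also give short certificates of incompleteness.

Verification and Enumeration are polynomially equivalent when Enumeration is measured in input plus output size. Their complexity is a long-standing open problem [2], [15, Problems 1–3]; see [1] for its status in October 2026. The known results are as follows.

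- The general bounds of Chazelle [9], and the output-sensitive bounds of Chan [8], are for fixed dimension. Chazelle's is $O(n\log n+n^{\lfloor d/2\rfloor})$ for $n$ points.
- Polynomial total time is known for special classes, including simple and simplicial polytopes [3, 6] and the vertices of 0/1-polytopes [7].
- The standard general methods have superpolynomial lower bounds [2, 5].
- Listing only the vertices of an unbounded polyhedron is NP-hard [16].

To my knowledge, no algorithm for any of the four problems was known to run in time $2^{o(d)}$ on all instances with input and output of size $d^{O(1)}$. Nor was a bound $2^{o(m+n)}$ known.

### New results

For $m,n,t\ge d+1$ put
$$\kappa(t)=\sqrt{(d+1)\ln\frac{t}{d+1}},\qquad T(d,m,n)=\min\bigl\{m^{5\kappa(n)},\;n^{5\kappa(m)}\bigr\}.$$
A $d$-polytope has at least $d+1$ vertices and at least $d+1$ facets, so smaller values of $m$ or $n$ give trivial instances.

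**Theorem A.** *Completeness of an $m\times n$ matrix can be decided in time $T(d,m,n)\,(mn)^{O(1)}$ and polynomial space. The same holds for Boundedness when $d$ is given.*

**Theorem B.** *The following tasks can be carried out in time $T(d,m,n)$ times a polynomial in $m$ and the input length.*

1. *List the $m$ facets of a $d$-polytope given by $n$ rational points.*
2. *List the $m$ vertices of a $d$-polytope given by $n$ rational inequalities.*
3. *Solve Verification for $m$ inequalities and $n$ points whose convex hull has dimension $d$.*

**Theorem C.** *From the $m\times n$ incidence matrix alone, without the dimension, one can decide in time $m^{2\sqrt n}(mn)^{O(1)}$ and polynomial space whether a pointed polyhedron is bounded, and which of its facets are bounded.*

Write $N=\max\{m,n\}$. Since $\ln x\le x-1$, we have $\kappa(t)\le\sqrt{t-d-1}$. Hence
$$T\le N^{5\sqrt{(d+1)\ln N}}\qquad\text{and}\qquad T\le N^{5\sqrt{N-d-1}}.$$
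Up to polynomial factors, all four problems are therefore solvable in time $2^{O(\sqrt N\log N)}$. If $N=d^{O(1)}$, then
$$T=2^{O(\sqrt d\,\log^{3/2}d)}.$$

These improvements concern variable dimension. For fixed $d$ the older polynomial bounds are better. Whether the four problems have polynomial algorithms remains open.

### The idea

Suppose that a list of facets misses one. We descend through faces that also miss a facet, until the omission becomes visible locally. A descent can go wrong by entering a face $F$ in which nothing is missing. But then either a local test finds the omission, or $F$ avoids many points of an affine basis of the missing facet. Doubling the weights of the points outside $F$ turns this into a bound on the number of wrong steps.

The reweighting technique is that of Littlestone [17] and Clarkson [10]. The recursion, with one free branch and several charged ones, is in the spirit of Fredman and Khachiyan [11]. The geometric fact that makes these tools apply is Lemma 3(ii).

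## 2. Known faces and a local test

Let $V$ be a set of $n$ points in a real affine space. A *face* is the intersection of $V$ with a face of $\operatorname{conv}V$. This includes $\varnothing$ and $V$. The *rank* of a face is $\operatorname{rk}X=1+\dim\operatorname{aff}X$, with $\operatorname{rk}\varnothing=0$. A *facet of $X$* is a face contained in $X$ of rank $\operatorname{rk}X-1$. Two facets of $X$ are *adjacent* if their intersection has rank $\operatorname{rk}X-2$.

We use three standard facts [18].

- **(F1)** The faces are closed under intersection and form a lattice graded by rank. Every face $W\subsetneq X$ is an intersection of facets of $X$.
- **(F2)** A face $W\subset X$ of rank $\operatorname{rk}X-2$ lies in exactly two facets of $X$.
- **(F3)** For a face $W\subsetneq X$, the facets of $X$ containing $W$ are connected under adjacency. (They form the graph of a face of the polar of $\operatorname{conv}X$.)

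Theorems A and B will follow from the next statement.

**Theorem 1.** *Let $2\le r\le\min\{m,n\}$. Let $V$ be a set of $n$ points with $\operatorname{rk}V\le r$, and let $\mathcal H$ be a list of $m$ faces. Given only $r$ and the set system $(V,\mathcal H)$, without coordinates, one can decide whether*
$$\operatorname{rk}V=r\ \text{ and every facet of }V\text{ occurs in }\mathcal H. \tag{$*$}$$
*The algorithm uses polynomial space and time $m^{5\kappa}(mn)^{O(1)}$, where $\kappa=\sqrt{r\ln(n/r)}$.*

Call a face *known* if it is $\varnothing$, $V$, or an intersection of members of $\mathcal H$. A known face $X$ is *complete* if all faces contained in $X$ are known, and *incomplete* otherwise. By (F1), an incomplete face has an unknown facet. Its rank is at least 2. Condition $(*)$ says that $V$ has rank $r$ and is complete.

The *coatoms* of a known face $X$ are the maximal known faces properly contained in $X$. For $X\ne\varnothing$ they are the maximal members of
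$$\{X\cap H: H\in\mathcal H,\ X\not\subseteq H\}\cup\{\varnothing\}.$$
There are at most $m$ of them, and they can be computed in polynomial time. A *step* passes from a known face to one of its coatoms. By taking steps, we can extend any chain of known faces to a maximal such chain in polynomial time. The length of a chain is its number of inclusions.

The following polynomial-time procedure applies to a known face $X$.

**CHECK$(X)$.**

- (a) For each coatom $Y$ of $X$, extend $Y\subset X$ to one maximal chain of known faces from $\varnothing$ to $V$. Reject if its length is less than $r$.
- (b) For each coatom $Y$ of $X$ and each coatom $W$ of $Y$, reject if no other coatom of $X$ contains $W$.

If $(*)$ holds, then all faces are known, and CHECK never rejects, by (F1) and (F2).

Conversely, suppose $X\neq\varnothing$ passes CHECK. Since $\operatorname{rk}V\le r$, the rank rises by exactly one at each inclusion of a chain of length $r$. So $\operatorname{rk}V=r$, and:

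- **(S1)** Every coatom of $X$ is a facet of $X$.
- **(S2)** If $Y,Y'$ are adjacent facets of $X$, and both $Y$ and $Y\cap Y'$ are known, then $Y'$ is known.

To see (S2), note that $Y$ is a coatom of $X$ and $Y\cap Y'$ is a coatom of $Y$. By (b), a second coatom of $X$ contains $Y\cap Y'$. By (S1) and (F2), that coatom is $Y'$.

For $\ell\ge1$, let **TEST$_\ell(X)$** run CHECK on every face reached from $X$ in at most $\ell-1$ steps, including $X$ itself. It makes at most $m^\ell$ calls to CHECK and uses polynomial space.

**Lemma 2.** *Suppose $X$ passes $\mathrm{TEST}_\ell$. If $W\subseteq X$ is known and $\operatorname{rk}X-\operatorname{rk}W\le\ell$, then every face between $W$ and $X$ is known.*

*Proof.* We use induction on $\ell$. The claim is trivial if the rank difference is at most one, so assume it is at least two.

Let $Y$ be any known facet of $X$ containing $W$. Then $Y$ passes $\mathrm{TEST}_{\ell-1}$, so by induction all faces between $W$ and $Y$ are known. In particular, if $Y'\supseteq W$ is a facet of $X$ adjacent to $Y$, then $Y\cap Y'$ is known. By (S2), so is $Y'$.

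Some coatom of $X$ contains $W$, and it is a known facet by (S1). By (F3), all facets of $X$ containing $W$ are therefore known. Every face between $W$ and $X$, other than $X$, lies in one of these facets and so is known. ∎

**Lemma 3.** *Let $\ell\ge2$, and let $X$ be an incomplete face that passes $\mathrm{TEST}_\ell$.*

*(i) Some coatom of $X$ is incomplete.*

*(ii) There is a set $B\subsetneq X$ with $|B|=\operatorname{rk}X-1$ such that $|B\setminus F|\ge\ell$ for every complete face $F$. Here $F$ need not be contained in $X$.*

*Proof.* (i) The face $X$ has an unknown facet, and by (S1) it has a known one. By (F3) with $W=\varnothing$, some known facet $Y$ is adjacent to an unknown facet $Y'$. By (S2), $Y\cap Y'$ is unknown. So $Y$ is incomplete.

(ii) Let $G$ be an unknown facet of $X$, and let $B\subseteq G$ be an affine basis of $\operatorname{aff}G$. If $F$ is complete, then $W=G\cap F$ is known. It contains the affinely independent set $B\cap F$, so
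$$\operatorname{rk}X-\operatorname{rk}W\le (|B|+1)-|B\cap F|=1+|B\setminus F|.$$
The unknown face $G$ lies between $W$ and $X$. By Lemma 2, the left side is at least $\ell+1$. ∎

## 3. Proof of Theorem 1

Choose an integer $k\ge2$ with $\kappa+1\le k\le\kappa+3$. The procedure below takes a known face $X$, positive integer weights $w$ on its points, and an integer budget $b\ge 0$. We write $w(S)=\sum_{v\in S}w(v)$.

**SEARCH$(X,w,b)$.**

1. Run $\mathrm{TEST}_{3k}(X)$. If it rejects, stop the entire algorithm and reject.
2. If $b=0$ or $\operatorname{rk}X\le1$, return.
3. Put $\Psi=w(X)+r-\operatorname{rk}X$. Choose a coatom $Y$ of $X$ minimizing $w(X\setminus Y)$.
4. If $w(X\setminus Y)\le k\Psi/r$, make two calls:
   - a *free descent*, SEARCH$(Y,w,b)$;
   - a *doubling*, SEARCH$(X,w',b-1)$, where $w'=2w$ on $X\setminus Y$ and $w'=w$ on $Y$.
5. Otherwise, for every coatom $Y'$ of $X$, make a *paid descent*, SEARCH$(Y',w,b-1)$.

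The algorithm calls SEARCH$(V,\mathbf 1,k)$ and accepts if no test rejects. The ranks in lines 2 and 3 need no coordinates: once the tests have passed, $V$ has rank $r$ and each descent lowers the rank by one.

### Running time

Each call makes at most one free descent. The calls therefore split into maximal runs of free descents, each containing at most $r\le m$ calls. Each call starts at most $m$ new runs, whose budget is lower by one. So there are at most $m^{2j}$ runs with budget $k-j$, and at most $2m^{2k+1}$ calls in all.

Each call runs CHECK at most $m^{3k}$ times. The total time is $m^{5k}(mn)^{O(1)}=m^{5\kappa}(mn)^{O(1)}$. The recursion depth is at most $r+k$ and the weights are at most $2^k$, so the space is polynomial.

### Correctness

If $(*)$ holds, no test rejects. Suppose that $(*)$ fails and the algorithm nevertheless accepts. Then every test passes. In particular $\operatorname{rk}V=r$, so $V$ is incomplete.

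We follow a path of calls from the root, keeping the current face incomplete:

- In line 4, take the free descent if $Y$ is incomplete. Take the doubling if $Y$ is complete.
- In line 5, descend to an incomplete coatom. One exists by Lemma 3(i).

Incomplete faces have rank at least 2, so this path can end only at a call with budget zero. We show that the budget stays positive. This is a contradiction, since the recursion tree is finite.

Consider a call $(X,w,b)$ on the path, reached after $z$ doublings and $g$ paid descents. Thus $b=k-z-g$. We bound $\Psi=w(X)+r-\operatorname{rk}X$ in two ways.

*Upper bound.* At the root $\Psi=n$. At every call $\Psi\ge r$, since $w(X)\ge|X|\ge\operatorname{rk}X$. The three kinds of move have the following effects.

- A free descent changes $\Psi$ by $1-w(X\setminus Y)\le0$.
- A doubling increases $\Psi$ by $w(X\setminus Y)\le k\Psi/r$.
- A paid descent changes $\Psi$ by $1-w(X\setminus Y')<1-k\Psi/r\le-(k-1)\Psi/r$.

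Consequently
$$\Psi\le n\exp\!\Big(\frac{kz-(k-1)g}{r}\Big). \tag{1}$$

*Lower bound.* Let $F_1,\dots,F_z$ be the coatoms used in the doublings, with repetitions allowed. They are complete by the choice of the path. The faces along the path are nested, so every $v\in X$ was present at every doubling. Hence
$$w(v)=2^{|\{i\,:\,v\notin F_i\}|}\qquad(v\in X).$$
The face $X$ is incomplete and passes $\mathrm{TEST}_{3k}$. The set $B$ from Lemma 3(ii) therefore satisfies
$$\prod_{v\in B}w(v)=2^{\sum_i|B\setminus F_i|}\ge2^{3kz}\ge e^{2kz}.$$
Since $B\subsetneq X$ and $|B|=\operatorname{rk}X-1$, we have $\Psi\ge w(B)+(r-|B|)$. Apply the arithmetic–geometric mean inequality to the weights of the points of $B$ together with $r-|B|$ ones. This gives
$$\Psi\ge r\exp(2kz/r). \tag{2}$$

Combining (1) and (2),
$$kz+(k-1)g\le r\ln(n/r)=\kappa^2\le(k-1)^2.$$
Thus $z+g\le k-1$ and $b\ge1$, as required. ∎

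## 4. Proof of Theorem A

Consider a submatrix of the incidence matrix of a $d$-polytope $Q$. Let $V$ be the set of its $n$ given vertices. Let $\mathcal H$ consist of the intersections of $V$ with the $m$ given facets. These sets are faces in the sense of Section 2. Put $r=d+1$.

If the submatrix is the whole matrix, then $(*)$ holds. Conversely, assume $(*)$. Then $\operatorname{conv}V$ is $d$-dimensional, and each of its facet inequalities is the inequality of a given facet of $Q$. Hence $Q\subseteq\operatorname{conv}V$. So $Q=\operatorname{conv}V$, and all vertices and facets of $Q$ are given.

Theorem 1 now gives the bound $m^{5\kappa(n)}$. The transposed matrix is an equivalent instance for the polar of $Q$, and this gives $n^{5\kappa(m)}$.

Finally, an unbounded pointed $d$-polyhedron is projectively equivalent to a $d$-polytope with a nonempty proper face removed [13, Section 2]. Its incidence matrix is therefore a proper submatrix of that polytope's incidence matrix. So Boundedness with $d$ given is a special case of Completeness. ∎

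## 5. Proof of Theorem B

We use that an optimal vertex of a rational linear program over a polytope can be found in polynomial time [12].

After restricting to the affine hull, assume that $V$ affinely spans $\mathbb R^d$, and put $r=d+1$. In the space of affine functions on $\mathbb R^d$, define
$$V^\circ=\Big\{h:\ h(v)\ge0\text{ for all }v\in V,\ \ \sum_{v\in V}h(v)=1\Big\}.$$
This is a $d$-polytope polar to $\operatorname{conv}V$. Its vertices are the normalized facet inequalities of $\operatorname{conv}V$, and they have polynomial encoding length. Each facet of $V^\circ$ is defined by one of the inequalities $h(v)\ge0$.

Given faces $W\subsetneq X$ and a point $v\in X\setminus W$, we can find in polynomial time a facet of $X$ that contains $W$ and avoids $v$. To do so, form $X^\circ$ using affine functions on $\operatorname{aff}X$. Then find a vertex maximizing $h(v)$ on the face of $X^\circ$ where $h|_W=0$. The maximum is positive by (F1).

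**Lemma 4.** *Suppose that $V$ has rank $r$ and its rational coordinates are available. If the algorithm of Theorem 1 rejects, then a facet of $V$ outside $\mathcal H$ can be found in polynomial additional time.*

*Proof.* We first find an unknown face $G$.

If CHECK rejects in (a), its maximal chain has consecutive members $W\subset X$ whose ranks differ by at least two. No known face lies strictly between them. Let $G$ be any facet of $X$ containing $W$.

If CHECK rejects in (b), then $Y$ is the only known face strictly between $W$ and $X$. Let $G$ be a facet of $X$ that contains $W$ and avoids a point of $Y\setminus W$.

In both cases $G$ is unknown. For each $v\in V\setminus G$, find a facet of $V$ that contains $G$ and avoids $v$. These facets intersect in $G$, so one of them is not in $\mathcal H$. ∎

To list the facets, first find $r$ affinely independent vertices of $V^\circ$. This is done by repeatedly maximizing and minimizing an affine function that vanishes on the vertices found so far, but not on all of $V^\circ$. Then use whichever of the following methods has the smaller bound.

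**First method.** Apply Theorem 1 to $V$ and the facets found so far. If it accepts, stop. Otherwise add a facet by Lemma 4 and repeat. There are at most $m$ rounds, each costing $m^{5\kappa(n)}$ times a polynomial.

**Second method.** Let $S$ be the set of vertices of $V^\circ$ found so far. Apply Theorem 1 to the point set $S$ and its $n$ faces
$$S_v=\{h\in S:h(v)=0\},\qquad v\in V.$$

If it accepts, every facet of $\operatorname{conv}S$ is defined by an inequality $h(v)\ge0$. Then $V^\circ=\operatorname{conv}S$, and we stop.

Otherwise Lemma 4 gives a facet of $S$ different from all the $S_v$. Its inequality is not valid on $V^\circ$. Indeed, a valid inequality that is tight at $d$ affinely independent points of $V^\circ$ defines a facet of $V^\circ$, so it would be equivalent to some $h(v)\ge0$. Maximizing the violation over $V^\circ$ therefore yields a new vertex. Add it to $S$ and repeat.

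There are at most $m$ rounds. Since $|S|\le m$, each costs $n^{5\kappa(m)}$ times a polynomial. This proves part 1.

For part 2, compute the affine hull and a relative interior point by linear programming. Then apply part 1 to the polar polytope.

For part 3, first check that all points satisfy the inequalities. Check also, by linear programming, that the solution set lies in $\operatorname{aff}V$. If both checks succeed, the two sets are equal exactly when every facet of $V$ is the set of points at which some given inequality is tight. Run the enumeration until it finishes or has found $m+1$ facets. In the second case answer no, and in the first compare the two lists. Every round starts with at most $m$ facets, so the stated bound holds. ∎

## 6. Proof of Theorem C

Without the dimension, chain lengths no longer certify ranks. We replace Lemma 3 by a homological argument. The chains used below are an algebraic form of the pulling construction that Joswig and Ziegler [14] use for their certificates.

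Let $P$ be a pointed polyhedron with vertex set $V$, and let $\mathcal H$ list the vertex sets of its facets. Known faces, coatoms and steps are defined as before.

For a nonempty known face $X$, let $P_X$ be the smallest face of $P$ containing $X$. Its vertex set is $X$. Call $X$ *bounded* if $P_X$ is bounded, and call $\varnothing$ bounded as well. A bounded face is complete, and all its subfaces are bounded.

It suffices to decide whether a given known face is bounded, for the following reasons.

- If some facet contains all of $V$, then $P$ is unbounded. Otherwise $P=P_V$.
- If the vertex set $X$ of a facet lies in a second facet, then the first facet is unbounded. Otherwise that facet equals $P_X$.

For a nonempty known face $X$, let $D(X)$ be the simplicial complex of all subsets of coatoms of $X$.

**Lemma 5.** *If $X$ is unbounded, then $D(X)$ is contractible.*

*Proof.* It is proved in [13, Section 4] that, for an unbounded pointed polyhedron, the poset of vertex sets of nonempty proper faces is contractible. No proper face of $P_X$ contains all of $X$. So for $P_X$ this poset consists of the known faces strictly between $\varnothing$ and $X$.

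Map each nonempty simplex of $D(X)$ to the smallest known face containing it. This is a closure operator on the face poset of $D(X)$, and its image is the poset just described. A poset is homotopy equivalent to its image under a closure operator [4, Corollary 10.12]. ∎

Call a known face $Y$ *even* if every coatom of a coatom of $Y$ is a coatom of exactly two coatoms of $Y$. This can be checked in polynomial time. Bounded faces are even by (F2).

We work with reduced simplicial chains over $\mathbb F_2$, allowing sums of simplices of different dimensions. For a point $v$ and a simplex $\sigma$, put $v*\sigma=\sigma\cup\{v\}$ if $v\notin\sigma$, and $v*\sigma=0$ otherwise. Extend this linearly. Then $\partial(v*a)=a+v*\partial a$ for every chain $a$.

Fix a linear order on $V$. Let $c(\varnothing)$ be the empty simplex, and put $z(\varnothing)=0$. For a nonempty known face $Y$ define
$$z(Y)=\sum_{W\text{ coatom of }Y}c(W),\qquad c(Y)=(\min Y)*z(Y).$$
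All simplices of $c(Y)$ are subsets of $Y$, and $z(Y)$ is a chain in $D(Y)$.

Put $e(Y)=\partial c(Y)+z(Y)$. Then $e(\varnothing)=0$, and $e(Y)=(\min Y)*\partial z(Y)$ for $Y\ne\varnothing$.

If $Y\neq\varnothing$ is even, the sum of $z(W)$ over its coatoms $W$ vanishes, because each term occurs twice. Therefore
$$\partial z(Y)=\sum_{W\text{ coatom of }Y}e(W). \tag{3}$$
If such a $W$ contains $\min Y$, then $\min W=\min Y$, and so $(\min Y)*e(W)=0$. Hence, for even $Y\neq\varnothing$,
$$e(Y)=\sum_{\substack{W\text{ coatom of }Y\\ \min Y\notin W}}(\min Y)*e(W). \tag{4}$$
By induction, $e(Y)=0$ for every bounded $Y$. That is, $\partial c(Y)=z(Y)$ for bounded $Y$.

**Lemma 6.** *If $X$ has a bounded coatom $F$, then $z(X)$ is not a boundary in $D(X)$.*

*Proof.* We use induction on $|X|$. If $F=\varnothing$, it is the only coatom. Then $D(X)=\{\varnothing\}$, and $z(X)$ is the empty simplex, which is not a boundary there.

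Let $F\ne\varnothing$, and suppose $z(X)=\partial a$ in $D(X)$. Write $a=a_1+a_2$, where $a_1$ collects the simplices contained in $F$. Consider
$$u=c(F)+\partial a_1=\sum_{\substack{W\text{ coatom of }X\\ W\ne F}}c(W)+\partial a_2 .$$
By the first expression, each simplex of $u$ lies in $F$. By the second, it also lies in another coatom of $X$. It therefore lies in a known face properly contained in $F$. So $u$ is a chain in $D(F)$, and $\partial u=\partial c(F)=z(F)$. This contradicts the induction hypothesis for $F$, whose coatoms are bounded. ∎

**Lemma 7.** *Let $X$ be unbounded, and suppose that all faces reached from $X$ in at most $k$ steps are even. Then $X$ has an unbounded coatom. Moreover, every coatom $F$ with $|X\setminus F|\le k$ is unbounded.*

*Proof.* Suppose that one of the two conclusions fails. Then $X$ has a bounded coatom. We will choose the order on $V$ so that $e(W)=0$ for all coatoms $W$ of $X$. By (3) and Lemma 6, $z(X)$ is then a cycle in $D(X)$ that is not a boundary. This contradicts Lemma 5.

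If all coatoms are bounded, any order works.

Otherwise there is a bounded coatom $F$ with $|X\setminus F|\le k$. Order the points of $X\setminus F$ first. We prove the following by induction on $j$:

> If $Y\subseteq X$ is known, $|Y\setminus F|\le j$, and all faces reached from $Y$ in fewer than $j$ steps are even, then $e(Y)=0$.

If $Y\subseteq F$, then $Y$ is bounded and $e(Y)=0$. Otherwise $j\ge1$, the face $Y$ is even, and $\min Y\notin F$. Every $W$ occurring in (4) then satisfies $|W\setminus F|\le j-1$. By induction $e(W)=0$, and so $e(Y)=0$.

Applying this statement with $j=k$ to the coatoms of $X$ finishes the proof. ∎

**The algorithm.** Put $k=\lceil\sqrt n\,\rceil$, and start at the known face in question. At a face $X$, proceed as follows.

1. If some face reached from $X$ in at most $k$ steps is not even, stop and answer "unbounded".
2. If some coatom $Y$ has $|X\setminus Y|\le k$, recurse on one such $Y$. Otherwise recurse on all coatoms.

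If line 1 never stops the algorithm, answer "bounded".

If the starting face is bounded, every face examined is even, so the answer is correct. Suppose it is unbounded and line 1 never stops the algorithm. By Lemma 7, every call on an unbounded face then makes a call on a smaller unbounded face. This is impossible.

Each branching in line 2 removes more than $k$ points, so a path of the recursion branches at most $\sqrt n$ times. The recursion tree has depth at most $n$ and at most $m^{\sqrt n}$ leaves. Each call costs $m^{k}(mn)^{O(1)}$. The total time is $m^{2\sqrt n}(mn)^{O(1)}$, and depth-first execution uses polynomial space. ∎
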